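\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\bC}{\mathbf C}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ot}{\otimes}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
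\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title[Secant ideals of Hermitian symmetric spaces]{Uniform Degree Bounds for Syzygies of Secant Ideals of Compact Hermitian Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Grassmannian, a spinor variety or a Lagrangian Grassmannian in its minimal embedding, in characteristic $0$. We show that the prime ideal of the $r$th secant variety of $X$ is generated in degrees bounded in terms of $r$ alone, and that the degrees of its $i$th syzygies are bounded in terms of $i$ and $r$ alone. The Grassmannian case was asserted by Laudone, but two essential steps of that argument fail, as we show by example. Our proof uses Howe duality to reduce the problem to a finiteness theorem for $\GL$-algebras, which we also prove.
\end{abstract}

\section{Introduction}

The Grassmannian of $d$-planes in $\bC^n$ sits in $\mathbf P(\bigwedge^d\bC^n)$ by the Pl\"ucker embedding. The maximal isotropic subspaces for a quadratic or symplectic form give two more families, the spinor varieties and the Lagrangian Grassmannians. Along with the quadrics and two exceptional varieties, these are the irreducible compact Hermitian symmetric spaces. Each has a minimal embedding, given by the ample generator of its Picard group. We write $\sigma_r(X)$ for the closure of the union of the linear spaces spanned by $r$ points of $X$, so $\sigma_1(X)=X$.

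Explicit information on the ideals of these secant varieties is mostly confined to $r=2$ \cite{LW,Ma,MM}. For general $r$, Draisma and Eggermont \cite{DE} showed that secant varieties of Grassmannians are cut out set-theoretically in a degree depending only on $r$, and asked about the ideals. The set-theoretic theory was extended to spinor varieties in \cite{CDEST}. We prove the ideal-theoretic statement for all of these families.

\begin{theorem}\label{A}
For each $r$ there is a constant $C(r)$ with the following property. If $X$ is an irreducible compact Hermitian symmetric space in its minimal embedding, then the prime ideal of $\sigma_r(X)$ is generated in degrees $\le C(r)$.
\end{theorem}

This is the case $i=1$ of a bound on all syzygies.

\begin{theorem}\label{B}
For each $i$ and $r$ there is a constant $C(i,r)$ such that, for every $X\subset\mathbf P(W^*)$ as in Theorem \ref{A},
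\[
\Tor_i^{\Sym W}(\bC[\sigma_r(X)],\bC)_d=0\qquad\text{for } d>C(i,r).
\]
\end{theorem}

The varieties are defined over $\mathbf Q$, so both theorems hold over any field of characteristic $0$. The proof does not give explicit constants.

\subsection{Outline of Argument}
As $X$ varies in one family, $W$ is an infinite sum of Schur functors, and the big cell of $X$ is a space of bilinear forms. The argument has four steps.
\begin{enumerate}
\item We first treat finitely many of these Schur functors at a time. In \S\S\ref{s2}--\ref{s5} we bound the syzygies of modules over any algebra generated by finitely many covariants of bilinear forms (Theorem \ref{local}).
\item A point of $\sigma_r(X)$ is a limit of sums of $r$ points of $X$, which may collide in clusters. In \S\ref{s6} we treat the modules that describe individual clusters. They are controlled by finitely many of the Schur functors in $W$, so the first step applies.
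\item In \S\ref{s7} we construct an abelian category that records how a module breaks into clusters.
\item In \S\ref{s8} we induct on the number of clusters. We compare a module with one in which each cluster has its own variables, and show that the difference has fewer clusters.
\end{enumerate}

\subsection{Relation to previous work}
\begin{itemize}
\item Sam \cite{Sa1,Sa2} proved the analogous theorems for Veronese embeddings using a Hopf ring. Set-theoretic results for Segre varieties are in \cite{DK}, and for general Pl\"ucker varieties in \cite{DE,Ne}.
\item Our starting point is \cite{La}, which states Theorems \ref{A} and \ref{B} for Grassmannians and adapts Sam's method. That proof needs the Pl\"ucker ideals to be closed under products $\ast_g$. For the Klein quadric $f$, the product $f\ast_{\rm id}(x_{12}x_{34})$ is computed in \cite[\S3.2]{La} to be half of
\[
x_{1256}x_{3478}+x_{1278}x_{3456}-x_{1356}x_{2478}-x_{1378}x_{2456}+x_{1456}x_{2378}+x_{1478}x_{2356}.
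\]
At $(e_1+e_7)\wedge(e_2+e_8)\wedge(e_3+e_5)\wedge(e_4+e_6)$ exactly one term is nonzero, so this is not a Pl\"ucker relation.
\item The proof in \cite[\S2]{La} also needs the divisibility order on monomials to have no infinite antichain. Divisibility forces one incidence matrix to be a submatrix of the other. Let $Z_n$ be the incidence matrix of an $n$-cycle and $\bar Z_n$ its entrywise complement. The matrices $(Z_n\,|\,\bar Z_n)$ with $n\ge5$ form an antichain: a column with three zeros must come from $Z_n$, and no cycle contains a shorter one. We use no result of \cite{La}.
\item Nagpal, Sam and Snowden \cite{NSS} proved noetherianity for the coordinate ring of one symmetric or skew form, and we follow their strategy of proving finiteness of $\Tor$. We also use ideas from the shift arguments of \cite{D,Na}, Snowden's use of super vector spaces \cite{Sn}, the generic category of \cite{SS}, and the Kempf--Lascoux--Weyman technique \cite{We}. The $C^*$-algebra in \S\ref{s7} is modelled on the graded $C^*$-algebras of the quantum $N$-body problem \cite{ABG}.
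\end{itemize}

\subsection{Conventions}
In \S\S\ref{s2}--\ref{s5}, a \emph{representation} is a direct sum of Schur functors $\bS_\lambda(V)$, each declared even or odd. It can be evaluated on super vector spaces. From now on \emph{degree} means $|\lambda|$. Algebras are supercommutative and generated by a representation of finite length. Ideals and modules are equivariant, and $\Sym$ and $\bigwedge$ follow the sign rule.

Algebras carry a further grading by rational numbers, called \emph{weight}, in which the generators are positive. Modules are graded and have finite length below any given weight. We write $O(i)$ for a quantity bounded by a constant times $i+1$. The \emph{$s$-hook} is the union of the first $s$ rows and the first $s$ columns. We put $[n]=\{1,\dots,n\}$.

\section{Points and Small Modules}\label{s2}

Let $\bV=\bC^{\infty|\infty}$. A {\bf point} of an algebra $C$ is a homomorphism $x$ from $C(\bV)$ to a field $\Omega\supset\bC$, which we may enlarge. Let $Z(I)$ be the set of points where an ideal $I$ vanishes, and let $\fp_x$ be the largest ideal vanishing at $x$. For even algebras, parts (a) and (b) below are in \cite{Sn}.

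\begin{lemma}\label{points}
\begin{enumerate}
\item[(a)] The sets $Z(I)$ satisfy the descending chain condition. Each is a finite union of sets $Z(\fp_x)$ with $\fp_x\supset I$. These $\fp_x$ can be taken stable under any connected group of automorphisms preserving $I$, and in particular homogeneous.
\item[(b)] A finitely generated ideal vanishing on $Z(I)$ is nilpotent modulo $I$.
\item[(c)] If an element $m$ of a module dies in the localization at $x$, then the submodule it generates is killed by an ideal not vanishing at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Modulo odd elements, $C(\bV)$ is an ordinary finitely generated $\GL$-algebra for the diagonal $\GL_\infty$. Its spectrum is $\GL$-noetherian by \cite{D}. So $Z(I)$ has finitely many irreducible components, and we take their generic points.

(b) Assume $I=0$. Let $s(v_1,\dots,v_e)$ be a multilinear element generating a subrepresentation that is not nilpotent. For every $n$, the product of $n$ copies of $s$ in disjoint variables is nonzero. For $n>k^2$, each irreducible representation of the symmetric group $\Sigma_n$ is spanned by vectors that are symmetric or alternating in some $k$ letters. So the product of $k$ copies survives symmetrizing or antisymmetrizing its first variables. One of the two choices works for all $k$. Hence we may replace all first variables by one vector, even or odd, and keep every product nonzero. Repeating this for $v_2,\dots,v_e$ gives a non-nilpotent element, which is nonzero at some point.

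(c) Suppose $fm=0$ in $M(T)$, where $T$ is finite-dimensional, $f$ is even, $f(x)\neq0$, and $m$ has degree $e$. Let $S$ be the subrepresentation generated by $m$. Applying a derivation in $\Hom(T,V)$ $e$ times gives $f^{e+1}S(V)=0$ in $M(T\oplus V)$. The elements with this property form an ideal, and it kills $S$.
\end{proof}

A point is {\bf generic} if $\fp_x=0$, and an algebra $R$ with a generic point is {\bf prime}. In a prime algebra a product of nonzero ideals is nonzero. A module is {\bf torsion} if each of its elements is killed by a nonzero ideal of $R$.

\begin{lemma}\label{transverse}
Let $M$ be a finite module over a noetherian local supercommutative $\bC$-algebra, and let $f_1,\dots,f_k$ lie in the maximal ideal. Let $X_1,\dots,X_k$ be derivations, acting compatibly on $M$, with $(X_if_j)$ invertible. Then the Koszul complex of $f$ on $M$ has no higher homology, and an element of $(f)M$ killed by all $X_i$ is zero.
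\end{lemma}

\begin{proof}
Recombine the $X_i$ so that $X_if_j=\delta_{ij}$. Applying monomials in the $X_i$ shows that the $(f)$-adic graded module of $M$ is $\Sym(f)\ot M/(f)M$. The operator $\sum f_iX_i$ acts on its $n$th piece by $n$. Both claims follow from the Artin--Rees lemma.
\end{proof}

\begin{definition}
Let $C$ be generated by $P$. Write $K(P;M)$ for the Koszul complex of a module $M$, and $H_i(P;M)=\Tor_i^{\Sym P}(M,\bC)$ for its homology. The module $M$ is {\bf small} if $H_i(P;M)$ has weight $O(i)$. The algebra $C$ is {\bf good} if every finitely generated module is small.
\end{definition}

Adding redundant generators $P'$ tensors the homology with $\bigwedge P'$, so the choice of $P$ does not matter. We use the following facts throughout.
\begin{itemize}
\item Small modules are finitely generated, by Nakayama's lemma.
\item If two terms of a short exact sequence are small, so is the third. In particular good algebras are noetherian.
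\item A module filtered finitely in each weight is small if its associated graded module is small.
\item (D\'evissage.) If $C/\fp\ot N$ is good for every prime quotient $C/\fp$, then $C\ot N$ is good. Indeed, the ideals $\fp$ are then finitely generated, so a product of them is zero by Lemma \ref{points}.
\end{itemize}

\section{Shifting}\label{s3}

Fix a super vector space $E$ of dimension $(m|m')$. Put $\Sh S=S(V\oplus E)$. The abelian Lie superalgebra $\fu=\Hom(E,V)$ acts on $\Sh S$. All $\fu$-actions below are locally nilpotent. The Cauchy formula gives
\begin{equation}\label{cofree}
\Hom_\fu(F,\Sh S)=\Hom(F,S).
\end{equation}
So $\Sh S$ is an injective $\fu$-module with invariants $S$, and every $\fu$-module embeds in one of this form.

Let $\Fr=\Sym(V\ot E^*)$, the ring of functions on maps $\ell\colon V\to E$. The {\bf fiber} $M^\natural$ of an $\Fr$-module $M$ is the fiber of $\Sh M$ at the projection $V\oplus E\to E$. It is a $\fu$-module. Modules over $C\ot\Fr$ will be graded by the weight of $C$, and their fibers inherit this grading. When we call such a module small, we add the degree to the weight, which makes $\Fr$ positively graded.

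\begin{lemma}\label{fiber}
The fiber functor is exact and takes small $C\ot\Fr$-modules to small $\Sh C$-modules. Every finitely generated $\fu$-equivariant $\Sh C$-module is the fiber of a finitely generated $C\ot\Fr$-module.
\end{lemma}

\begin{proof}
Exactness follows from Lemma \ref{transverse}, with derivations from $\mathfrak{gl}(V\oplus E)$. Since $K(P;M)^\natural=K(\Sh P;M^\natural)$, smallness is preserved.

By the Cauchy formula and \eqref{cofree}, $\Hom_{\Fr}(\Fr\ot S,\Fr\ot S')=\Hom_\fu(\Sh S,\Sh S')$. So the right adjoint $\rho$ of the fiber functor sends $\Sh S$ to $\Fr\ot S$. By left exactness, $(\rho F)^\natural=F$ for all $F$. If $F$ is a $\Sh C$-module, then $\rho F$ is a $C$-module by adjunction. A large enough finitely generated submodule has the same fiber.
\end{proof}

Now consider $\fu$-modules with a compatible polynomial action of $\GL(E)$. On this category let $\Gamma$ be the right adjoint of $\Sh$. The indecomposable injectives are $\Sh(\bS_\beta)\ot\bS_\alpha(E)$ with $\bS_\alpha(E)\ne0$, and $\Gamma$ sends such an object to $\bS_\beta\ot\bS_\alpha$. It follows that $R\Gamma(\Sh S\ot F)=S\ot R\Gamma F$. If $F$ is a $\Sh C$-module, then $R\Gamma F$ is a complex of $C$-modules.

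\begin{lemma}\label{bott}
\begin{enumerate}
\item[(a)] If $F$ has total degree $n$ in $V$ and $E$, then $R^p\Gamma F\neq0$ implies $p=O(\sqrt n)$.
\item[(b)] If $\beta\ne\varnothing$ and $\bS_{\beta'}(E)\neq0$, then $R\Gamma(\bS_\beta V)=0$.
\item[(c)] If $F$ is a small $\Sh C$-module, then $H_i(P;R\Gamma F)$ vanishes for $i\ll0$ and has weight $O(|i|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an auxiliary space $U=U_1\oplus U_2$. Let $I\subset S=\Sym(V\ot U)$ be generated by the Cauchy summand of rectangular shape $a\times b$, where $a=m+1$ and $b=m'+1$. Each simple object is a summand of $\bigwedge(V\ot U_1)\ot\Sym(E\ot U_2)$, which has the injective resolution $\bigwedge(\Sh V\ot U_1)\ot\Sym(E\ot U)$. Applying $\Gamma$ gives $K(V\ot U_1;S/I)$, with cohomological degree equal to the $U_1$-degree in $S/I$. Its homology is a subquotient of $\Tor^S(S/I,\bC)\ot\Sym(V\ot U_2)$, and $\Tor_i^S(S/I,\bC)_j$ contributes only to cohomological degrees $\le j-i$.

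By \cite[Theorem 3.1]{RW}, for each constituent of $\Tor_i^S(I,\bC)_j$ there is $k\geq0$ such that its diagram contains the $(a+k)\times(b+k)$ rectangle and $j-i\le(a+k)(b+k)-k^2-2k$. This proves (a). For (b), take $U_2=0$ and $U_1=E$, so that $I=0$.

For (c), we have $K(P;R\Gamma F)=R\Gamma K(\Sh P;F)$. By (a), $H_j(\Sh P;F)$ contributes only to homological degrees between $j-O(\sqrt j)$ and $j$.
\end{proof}

\begin{lemma}\label{invariants}
Let a reductive group $G$ act on $C$, preserving weights. If $C\ot N$ is good, then $C^G$ is finitely generated and $C^G\ot N$ is good.
\end{lemma}

\begin{proof}
Finite generation follows from the Reynolds operator. Write $C$ as a quotient of $A=\Sym(w\ot X)$, where $w$ is a finite-dimensional $G$-module and $G$ acts trivially on $X$. Let $D=\Sym(w^{\oplus\dim w})$. Every constituent of $w^{\ot n}$ occurs in $D_n$.

Regard $B=(A\ot D)^G$ as a functor of $X$. Its diagrams have at most $\dim w$ rows. So it is finitely generated, and $B=R\Gamma(B(E))$ for $E=\bC^{\dim w}$. The module $B(E)$ is small by Hilbert's syzygy theorem, so $B$ is small by Lemma \ref{bott}(c). Consequently, if $P'$ generates $A^G$, then $H_i(P';(A\ot D_n)^G)$ has weight $O(i+n)$.

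Let $M$ be a finitely generated $C^G\ot N$-module, and let $P_N$ generate $N$. Take the minimal resolution of $C\ot_{C^G}M$ over $A\ot\Sym P_N$. The generators of its $j$th term have weight $O(j)$, so their $G$-constituents occur in powers $w^{\ot n}$ with $n=O(j)$. Taking invariants resolves $M$ by modules to which the preceding estimate applies.
\end{proof}

\section{Removing Linear Forms}\label{s4}

Let
\[
Q=\Sym\bigl(\Sym^2V\ot\bC^{u_+}\oplus{\textstyle\bigwedge^2}V\ot\bC^{u_-}\bigr),\qquad u=u_++u_-,\qquad Y=\Fr\ot Q.
\]
A {\bf basic} algebra is one obtained from some $Y$ by adjoining finitely many even or odd variables of degree $0$. Any positive weights are allowed. A point of $Y$ is a map $\ell\colon\bV\to E$ together with bilinear forms $q=(q_1,\dots,q_u)$. It is {\bf independent} if $\ell$ is surjective and every nonzero linear combination of the $q_i$ has infinite rank.

\begin{lemma}\label{independent}
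An independent $\Omega$-point is generic for $\Omega\ot Y$. More precisely, no nonzero subrepresentation of degree $n$ vanishes at $(\ell,q)$ if $\ell$ is surjective and all nonzero combinations of the $q_i$ have rank large in terms of $n$, $u$ and $\dim E$.
\end{lemma}

\begin{proof}
A multilinear function in $\Omega\ot Y$ is a sum over partial matchings of its arguments, where pairs are fed to $q$ and the other arguments to $\ell$. Choose a matching with nonzero coefficient and as many pairs as possible. On any subspace of bounded codimension the values $q(v,v')$ span $\Omega^u$. So we can make the chosen term nonzero by first choosing the unmatched vectors, and then choosing each pair in $\ker\ell$ and orthogonal to all earlier vectors. All other terms then vanish.
\end{proof}

A {\bf presentation} of a point $x$ of $C$ is a homomorphism $\phi\colon C\to\Omega\ot Y$, not necessarily preserving weights, together with an independent point that pulls back to $x$. Then $\ker\phi=\fp_x$. We call $C$ {\bf quadratic} if all its points have presentations. We call $\phi$ {\bf concise} if no linear change of the $q_i$ makes it independent of one of them. The translations of $q$ that fix $\phi$ form a subrepresentation, so a concise $\phi$ is fixed by no nonzero translation.

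\begin{lemma}\label{limits}
Finitely generated subalgebras of basic algebras, and their quotients, are quadratic.
\end{lemma}

\begin{proof}
A form of finite rank is a polynomial in linear forms, so basic algebras are quadratic. By \cite[Theorem 1.5]{BDES}, over an algebraically closed field every point in the image closure of a map $\pi$ of affine $\GL$-spaces equals $\lim_{t\to0}\pi(\sum_{j\ge-a}y_jt^j)$. Apply this to even points on $\bV$, with the diagonal $\GL_\infty$. The constant term is an equivariant polynomial in finitely many $y_j$. So every point of the subalgebra comes from a point of a larger basic algebra.
\end{proof}

Let $\partial R(V)$ be the part of $R(V\oplus\bC)$ that is linear in the extra vector. There is a pairing $\partial R\ot V\to R$, so at a point each element of $\partial R$ gives a linear form. The next lemma recovers the linear forms of a presentation from $R$.

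\begin{lemma}\label{linear}
Let $R$ be prime and quadratic. There are a graded submodule $\cU\subset\partial R$, a super vector space $E$, and a nonzero finitely generated ideal $\fc$ with the following properties.
\begin{enumerate}
\item[(a)] Every generic point $x$ has a presentation, with the least possible $u$, in which $\ell$ takes values in $E$ and its components span the same space as $\cU(x)$.
\item[(b)] At each point outside $Z(\fc)$, the module $\cU$ is locally free of rank $\dim E$, and a basis gives independent linear forms.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a presentation $\phi$ of a generic point with $u$ minimal, and then with $\dim E$ minimal. It is concise, and it embeds $R$ in $\Omega\ot Y$. We have $\partial Y=Y\ot(E^*\oplus V^u)$. Let $\cU$ consist of the elements of $\partial R$ whose $V^u$-component is zero.

\emph{Step 1.} Let $T$ be a large finite-dimensional super vector space and $y=(\ell,q)$ a general point of $Y(T)$. Suppose that a homogeneous vector $(a,\mu)\in E\oplus(T^*)^u$ annihilates the values of $\partial R(T)$ at $y$. We claim that $a=0$, that each $\mu_i$ is a combination of the components of $\ell$, and that this relation holds identically on $Y$.

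Write $\mu=\mu^0+\mu'$, with $\mu^0$ in the span of $\ell$ and $\mu'$ in a complement. Adjoin to $\ell$ a basis of the span of the $\mu'_i$. By Lemma \ref{independent} the relation holds identically, and hence separately for $(a,\mu^0)$ and $(0,\mu')$. Pulling back along $(1,\varepsilon)\colon V\to V\oplus\bC$ shows that $\phi$ is killed by the corresponding vector fields
\[
\ell\mapsto a\varepsilon,\qquad q_i\mapsto\mu_i\cdot\varepsilon.
\]
Here $\varepsilon$ is any linear form of the appropriate parity, with coefficients in a Grassmann algebra, and $\cdot$ is the symmetric or skew product according to the type of $q_i$. Conciseness forces $\mu'=0$.

Suppose $a\neq0$. Choose coordinates so that the field sends $\ell_1$ to $\varepsilon$ and kills the other $\ell_j$. Write $\mu_i=c_i\ell_1+\mu_i''$ with $\mu_i''$ a combination of the other $\ell_j$. Replacing $q_i$ by $q_i-\mu''_i\cdot\ell_1$ removes $\mu''_i$. The commutator of the fields for $\varepsilon$ and $\varepsilon'$ translates $q_i$ by $c_i(\varepsilon\cdot\varepsilon'-\varepsilon'\cdot\varepsilon)$, so this is zero. After replacing $q_i$ by $q_i-\frac12c_i\ell_1\cdot\ell_1$, the map $\phi$ is therefore independent of $\ell_1$. This contradicts minimality and proves the claim.

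\emph{Step 2.} Let $T=T_1\oplus T_2\oplus T_3$, with $T_1,T_2$ large and $T_3$ much larger. Let $\cO$ be the local ring of $\Omega\ot Y(T)$ at its minimal prime, and $\cO'\subset\cO$ the corresponding localization of $R(T)$. By Step 1 and Nakayama's lemma, for $k=1,2$ the $\cO$-span of $\partial R(T_k)$ is $(\cO\ot E^*)\oplus L_k$, where $L_k$ is a direct summand of $\cO\ot T_k^u$. Choose bases of these two spans from $\partial R(T_1)$ and $\partial R(T_2)$. The relations between the two bases correspond to the intersection $\cO\ot E^*$.

Pairing with $T_3$ is split injective on $\cO\ot(E^*\oplus T_1^u\oplus T_2^u)$. So the matrix pairing the two bases with $T_3$ has constant rank over $\cO$. Its entries lie in $R(T)$, so its kernel is defined over $\cO'$. Clearing denominators gives elements of $\cU$ that span $\cO\ot E^*$.

\emph{Step 3.} If $\varphi\in\partial R$ has nonzero $V^u$-component, then its translates span an infinite-dimensional space of linear forms at $x$. To see this, make $\varphi$ multilinear and vary the vector in the $V^u$-component. So $\cU$ consists exactly of the elements whose translates have finite-dimensional span at $x$. A bound on the dimension of such a span is expressed by the vanishing of an ideal. Hence $\cU$ and $\dim\cU(x)$ do not depend on the generic point, and $\cU$ is graded. Step 2 shows that this dimension is $\dim E=(m|m')$, which proves (a).

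For $\lambda=((m'+1)^m,m')$, the image of $\bS_\lambda\cU\ot\bS_\lambda V\to R$ is nonzero, and it vanishes wherever the span of $\cU$ is smaller. Let $\fc$ be a nonzero finitely generated subideal. Outside $Z(\fc)$ there is an invertible matrix $(\varphi_i(v_j))$ of size $\dim E$, with $\varphi_i\in\cU$. Then $(\ell_i(v_j))$ is invertible in the corresponding localization of $\Omega\ot Y$. So an element of $\cU$ vanishing on all $v_j$ is locally zero, and the $\varphi_i$ are a basis.
\end{proof}

A presentation as in Lemma \ref{linear}(a) gives a map $R\ot\Fr\to\Omega\ot Y$, and on fibers a map $\Sh R\to\Omega\ot\Sh Q$. When its kernel is homogeneous, we call the image $\tilde R$ a {\bf chart} of $R$. By \eqref{cofree}, the $\fu$-invariants of a chart lie in $\Omega\ot Q$, so they involve no linear forms.

\begin{proposition}\label{reduction}
Let $R$ be prime and quadratic. Let $\cN$ be a class of algebras closed under tensoring with the algebras $\Fr$ and under adding the degree to the weight. Suppose $R/I\ot N$ is good for all $I\neq0$ and $N\in\cN$. Suppose also that each chart $\tilde R$ satisfies one of the following.
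\begin{enumerate}
\item[(i)] $\tilde R\ot\Sh N$ is good for all $N\in\cN$.
\item[(ii)] $\tilde R^{\fu}$ contains a finitely generated graded subalgebra $B\ne\bC$ with $B\ot\cN\subset\cN$.
\end{enumerate}
Then $R\ot N$ is good for all $N\in\cN$.
\end{proposition}

\begin{proof}
Let $J\subset\Sh R$ be the ideal generated by pairing $\Sh\cU$ with $V\subset V\oplus E$.

\emph{Step 1: finitely generated $\fu$-equivariant modules over $(\Sh R/J)\ot\Sh N$ are small.} By Lemma \ref{fiber} these are fibers of modules over $(R\ot\Fr)/I\ot N$, for ideals $I$ with $I^\natural\supset J$. We use noetherian induction on $Z(I)$, for all $N$ at once. By d\'evissage we may assume $I=\fq$ is the ideal of a point $(x,\ell)$. (In the d\'evissage, replace each prime by a finitely generated subideal with the same fiber.)

If $\ell$ is not surjective, the fiber is zero. If $x$ is not generic, we use the hypothesis on $R/\fp_x$ and Lemma \ref{fiber}. Otherwise $\cU(x)$ kills $\ker\ell$, so it is the span of $\ell$, and $\Sh R/\fq^\natural$ is a chart $\tilde R$. Case (i) is then immediate.

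In case (ii), filter a module $F$ by powers of the ideal $(B_+)$. Then $\operatorname{gr}F$ is a finitely generated equivariant module over $\tilde R/(B_+)\ot B\ot\Sh N$. Here we take $B$ to be generated in a single weight, which we can arrange by passing to a Veronese subalgebra and closing $\cN$ under finite group invariants, using Lemma \ref{invariants}. Extend scalars from $B$ to $\Sh B$. The result is small by induction, since $B\ot N\in\cN$. Now grade $\Sh B$ by degree in $E$. The Koszul complex of $\operatorname{gr}F$ is the degree zero part of the Koszul complex of the extended module. So $\operatorname{gr}F$ and $F$ are small.

\emph{Step 2.} Let $M$ be a finitely generated $R\ot N$-module and put $F=\Sh M/J\Sh M$. We claim that the cone of $M\to R\Gamma F$ has torsion cohomology. The module $F$ is the zeroth homology of the Koszul complex
\[
\textstyle\bigwedge_{\Sh R}(V\ot\Sh\cU)\ot_{\Sh R}\Sh M=\bigoplus_\beta\bS_\beta V\ot\Sh(\bS_{\beta'}\cU\ot_RM).
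\]
Outside $Z(\Sh\fc)$ this complex has no higher homology. That is clear where $J$ does not vanish. Where $J$ vanishes, it follows from Lemmas \ref{linear}(b) and \ref{transverse}, with derivations in $\Hom(V,E)$. By Lemma \ref{points}, each element of the higher homology is killed by a power of $\Sh\fc$, so $R\Gamma$ of that homology is torsion.

Now apply $R\Gamma$ to a summand with $\beta\ne\varnothing$. If $\bS_{\beta'}E\neq0$, we get zero by Lemma \ref{bott}(b). If $\bS_{\beta'}E=0$, then $\bS_{\beta'}\cU$ is torsion. The summand $\beta=\varnothing$ gives $M$. Everything is finite in each weight, so the claim follows.

\emph{Step 3.} By Step 1 and Lemma \ref{bott}(c), the complex $R\Gamma F$ is bounded and satisfies the estimate defining smallness. Its top cohomology is therefore finitely generated. In positive cohomological degree it is torsion, hence small by hypothesis. Truncating repeatedly shows that $\Gamma F$ is small. The cokernel of $M\to\Gamma F$ is finitely generated and torsion, so the image is small. The kernel is then finitely generated and torsion, so $M$ is small.
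\end{proof}

\section{Covariants of Bilinear Forms}\label{s5}

\begin{proposition}\label{basic}
Basic algebras are good.
\end{proposition}

\begin{proof}
We induct on $u$. Let $\cN$ be the class of basic algebras with $u=0$. We first show that $R\ot N$ is good for every prime quotient $R\neq Q$ of $Q$ and every $N\in\cN$, by noetherian induction and Proposition \ref{reduction}. A chart of $R$ involves fewer than $u$ forms, and its generators of degree $2$ are linear combinations of those forms. Treat the coefficients as variables of degree $0$. By the first fundamental theorem for $\GL$, the chart is a quotient of a ring of reductive invariants of a basic algebra with fewer forms. So (i) holds by Lemma \ref{invariants}.

Now let $R$ be a prime quotient of a basic algebra, with generic point $x$. We induct on $\dim E$, and by noetherian induction we assume that finitely generated torsion $R$-modules are small. If some combination of the forms at $x$ has finite rank, the first paragraph applies. If $\ell$ is not surjective, then $R$ is a quotient of reductive invariants of a basic algebra with smaller $E$. Otherwise Lemma \ref{independent} gives $R=D\ot Y$, where $D$ is a domain in degree $0$.

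Choose an independent $\bC$-point of $Y$ that is an orthogonal sum of finite-dimensional blocks, each supporting just one of the $\ell_j$ or $q_i$. Let $y_0\in\operatorname{Spec}Y(T)$ be a finite part of it. For a module $M$, let $\Delta M$ be the restriction of $M(T\oplus V)$ along $y\mapsto y_0\oplus y$. Give the blocks weights such that the nonzero coordinates of $y_0$ have weight $0$. Then $\Delta M$ is a graded $R$-module. If $M$ is generated in degrees $\le e$, the cokernel of $M\to\Delta M$ is generated in degrees $<e$.

The kernel of $M\to\Delta M$ is torsion. Indeed, an element of the kernel lies in $(f)M(T\oplus V)$, where the $f$ are the equations of $y_0\oplus\operatorname{Spec}Y(V)$. It is killed by the derivations in $\Hom(T,V')$ for an auxiliary space $V'$. For large $V'$ these satisfy the hypothesis of Lemma \ref{transverse} at a general zero of $f$. Now apply Lemma \ref{points}(c).

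We claim that for suitable successive choices of $y_0$, an iterate $\Delta^kM$ becomes free after inverting the nonzero homogeneous elements of $D$. Split off free summands, which $\Delta$ preserves, and let $S$ generate what remains. Let $S_1$ be an irreducible summand of $S$ of top degree $e$. If $S_1$ occurs in no relation, it also splits off. Otherwise choose a relation over some $T$ whose $S_1$-component is nonzero at $y_0$. Apply the maps $(1,t\varphi)\colon T\to T\oplus V$ and take the coefficient of $t^e$. This expresses $S_1(V)$ in terms of the other generators of $\Delta M$. So the multiplicity in top degree drops, and the new generators have lower degree. By lexicographic induction the process stops.

Thus $\Delta^kM$ has a free submodule with torsion quotient, and is small. The cokernel of $M\to\Delta^kM$ is small by induction on the degree of generation. So the image is small, the kernel is finitely generated and torsion, and $M$ is small.
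\end{proof}

From now on, $\cN$ is the class of algebras whose tensor product with every basic algebra is good. Filtering a module by powers of a set of generators of a single weight and degree shows that adding the degree to the weight does not affect this class. We call $R$ {\bf very good} if $R\ot\cN\subset\cN$. Basic algebras are very good. Very good algebras are good, and they are closed under tensor products, quotients and reductive invariants.

Let $c\cong\bS_\lambda$ be a nonzero subrepresentation of $\Omega\ot Q$ of degree $2a>0$. After discarding forms, assume it is concise. It is given by a vector $z\in\Omega\ot\Hom(\bS_\lambda,Q)$. Let $H=\GL_{u_+}\times\GL_{u_-}$, and let $Z$ be the closure over $\bC$ of the orbit of $z$. The $\bC$-algebra $\bC[c]$ is the subalgebra of
\[
B=(\bC[Z]\ot Q)^H
\]
generated by the covariant $(z,q)\mapsto z(q)$. We grade $B$ by degree in $z$.

\begin{lemma}\label{birational}
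There is a nonzero ideal $\fc\subset\bC[c]$ with $\fc^jB_{\le j}\subset\bC[c]$ for all $j$. The dimension of $\bC[c](\bC^n)$ is $un^2/2+O(n)$.
\end{lemma}

\begin{proof}
Let $(z,q)$ be the generic point of the ordinary scheme $Z\times\operatorname{Spec}Q(\bC^\infty)$, and let $(z',q')$ be a conjugate of it over the fraction field of $\bC[c]$. Write $q'=g(q,q'')+\beta(\ell)$, where $(\ell,q,q'')$ is independent, $g$ is linear and $\beta$ is quadratic. The map $g$ is surjective. By Lemma \ref{independent}, the equation $z(q)=z'(g(q,q'')+\beta(\ell))$ holds identically. Since $z'$ is concise, $\beta=0$ and $g$ does not involve $q''$. So the two points are in one $H$-orbit, and $B$ and $\bC[c]$ have the same fraction field.

The algebra $B$ is finitely generated by Lemma \ref{invariants}. Apply Lemma \ref{points}(c) to the images of its generators in $B/\bC[c]$ to obtain $\fc$. For the dimension, note that the values of $B_1$ determine the span of the $q_i$, again because $z$ is concise.
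\end{proof}

\begin{proposition}\label{oneform}
Let $u=1$ and let $P=\bS_\nu\subset Q$. Then $R=\bC[P]$ is very good.
\end{proposition}

\begin{proof}
Put $|\nu|=2a$, and write $Q_k$ for the part of degree $k$ in $q$. We induct on $a$, treating skew forms before symmetric ones.

\emph{Step 1: proper quotients of $R$ are very good.} We use noetherian induction and Proposition \ref{reduction}(ii). In a chart of a proper prime quotient, choose an irreducible $c$ of top degree in the image of $\Sh P$. It is $\fu$-invariant. If it has degree $0$, then $\bC[c]$ is basic. Otherwise $c$ involves just one form, by the dimension count in Lemma \ref{birational}. If its degree is $2a$, then $\bC[c]$ is a proper quotient of the domain $R$. It then has smaller dimension, so its form is skew and the form of $R$ is symmetric. In all cases $\bC[c]$ is very good by induction.

\emph{Step 2: comparison with $Q$.} Let $N\in\cN$ be generated by $P_N$, and let $M$ be a finitely generated $R\ot N$-module. Passing to the $P$-adic graded module, assume that $M$ is also graded by $q$-degree and generated in $q$-degree $0$. Let $M'=Q\ot_RM$ and let $\bar M$ be the image of $M$ in it. By Lemma \ref{birational}, $\fc Q_a\subset R$. So $M\to\bar M$ has torsion kernel, and by Step 1 it suffices to show that $\bar M$ is small.

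Filter $M'$ by the submodules $P^jM'$. Let $G\subset\operatorname{gr}M'$ be the sum over $j$ of the parts of $\operatorname{gr}^jM'$ of $q$-degree $\ge a(j+1)$. It is a finitely generated module over $R/\fc\ot Q\ot N$, so it is small. The module $M'$ is small too. In each $q$-degree, just one graded piece of $M'$ lies outside $G$. It follows that
\begin{equation}\label{uniform}
H_i(P_N;\bar M_{aj})\quad\text{and}\quad H_i(Q_1\oplus P_N;P^jM')\quad\text{have weight } O(i+j).
\end{equation}
Let $K^j$ be the subcomplex of $K(P\oplus P_N;M')$ with terms $\bigwedge^kP\ot\bigwedge P_N\ot P^{j-k}M'$, where nonpositive powers of $P$ mean the unit ideal. In $q$-degree $ad$, the complex $K^d$ is $K(P\oplus P_N;\bar M)$, and $K^j/K^{j+1}$ for $j<d$ is a piece of $K(P\oplus P_N;G)$. Since $G$ is small, there is $j=O(i)$ with
\begin{equation}\label{walk}
H_i(P\oplus P_N;\bar M)_{ad}=H_i(K^j)_{ad}\qquad\text{for all } d\geq j.
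\end{equation}
By \eqref{uniform}, it is enough to show that \eqref{walk} vanishes unless $d=O(i)$. Let $\bS_\lambda$ occur in it.

\emph{Step 3: $\lambda$ has $O(i)$ boxes outside a fixed hook.} Let $K=K(P;Q)$, a dg algebra with $H_0(K)=D=Q/(P)$. Every point of $D$ is a form of finite rank. So the prime quotients of $D$ embed in algebras $\Omega\ot\Fr$, and by d\'evissage all diagrams of $D$ lie in some $s$-hook.

For a dg $K$-module $L$, the homology of $L\ot^{\mathbf L}_K\bC$ is a subquotient of $H(L\ot_Q^{\mathbf L}\bC)\ot\Sym P$, with $P$ in homological degree $2$. Since $D$ is small, its minimal semifree resolution over $K$ has generators $T_n$ of weight $O(n)$, with $T_0=\bC$ and $T_1=0$. Hence, for $k>0$, $H_k(K)$ is a subquotient of $\bigoplus_{n\ge2}H_{k+1-n}(K)\ot T_n$. By induction, $H_k(K)$ lies in the tensor product of $D$ with a representation of degree $O(k)$. Now take $L=K^j$ and use \eqref{uniform}. We find that $\lambda$ has $O(i)$ boxes outside the $s$-hook.

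\emph{Step 4: $\lambda$ has no large gaps.} By \eqref{uniform}, $K^j$ is quasi-isomorphic to a complex of free modules $Q\ot S_k$ in which $S_k$ has degree at most $n=O(i)$ for $k\le i+1$. Suppose $\lambda_h-\lambda_{h+1}>n$. Multiplication by the highest weight vector of $\bS_{(2^h)}\subset Q$ maps the highest weight vectors of weight $\lambda$ in $Q\ot S_k$ injectively to those of weight $\lambda+(2^h)$. (For a skew form the gap forces $h$ to be even.) It is bijective by the Littlewood--Richardson rule, since in each relevant skew diagram the first $h$ rows are disconnected from the others. It also commutes with the differential.

So $\lambda+ka(2^h)$ occurs in \eqref{walk} for all $k\ge0$, with $d$ increasing. This is impossible, because $H_i(P\oplus P_N;\bar M)$ is finite-dimensional on any fixed super vector space. The same argument on odd spaces bounds the gaps between columns. With Step 3 we get $|\lambda|=O(i)$, and so $d=O(i)$.
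\end{proof}

\begin{lemma}\label{spread}
For any nonzero irreducible $c\subset\Omega\ot Q$ of positive degree, $\bC[c]$ contains a very good graded subalgebra other than $\bC$.
\end{lemma}

\begin{proof}
Keep the notation of Lemma \ref{birational}. Choose an irreducible $c'\subset\fc\cap B_e$ with $e\ge1$. It is given by an equivariant map $Z\to\Hom(c',Q)$. Let $Z'$ be the closure of the image, and let $B'=(\bC[Z']\ot Q)^H\subset B$, graded by degree on $Z'$. Then
\begin{equation}\label{conductor}
(c')^{ej}B'_j\subset\bC[c].
\end{equation}

We claim there are $s$ and $b$ such that every diagram in $(B'/c'B')_j$ has at least $2j-b$ boxes in the $s$-hook. By d\'evissage it suffices to consider elements of bounded $H$-weight in an $H$-stable prime quotient of $(\bC[Z']\ot Q)/(c')$. Let $(z,q)$ be its generic point. After moving by $H$, write $q=(q^1,q^2)$, with $q^1$ independent and $q^2$ of finite rank. By Lemma \ref{independent}, $z(q^1,0)$ vanishes identically. So $z$ has positive weight for the torus scaling $q^2$. The elements in question, of degree $j$ on $Z'$, therefore have degree at least $j-O(1)$ in $q^2$ at this $z$. Since $q^2$ is quadratic in finitely many linear forms, the claim follows.

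Let $\nu$ be the $t\times t$ square, with $t$ even. Let $S\subset Q$ be generated by the covariants $\bS_\nu$ of all linear combinations of the symmetric forms and of all linear combinations of the skew forms. Finitely many combinations suffice, so $S$ is very good by Proposition \ref{oneform}. Hence $B''=(\bC[Z']\ot S)^H\subset B'$ is very good.

Each diagram $\lambda$ of $S$ has rows and columns of length at most $|\lambda|/t$. So a diagram of $B''_j$ has at most $\eta j$ boxes in the $s$-hook, where $\eta=4aes/t$, and the same holds for its subdiagrams. Applying the claim repeatedly gives
\[
B''_j\subset(c')^{j-j'}B'_{j'},\qquad j'=\lfloor(\eta j+b)/2\rfloor.
\]
For $t$ large and then $j$ large, \eqref{conductor} gives $B''_j\subset\bC[c]$. A high Veronese subalgebra of the domain $B''$ is what we want, provided $B''\neq\bC$.

To check this, take the first $k$ forms of one type. Their covariants in $S$ span $\Sym^{t^2/2}\bC^k\ot\bS_\nu$. At a general point the components indexed by a basis of $\Sym^{t^2/2}\bC^k$ are linearly independent, since a relation would hold identically by Lemma \ref{independent}. Their exterior product is a nonzero highest weight vector for $H$, of weight a multiple of $(1^k)$. So $S$ contains a multiple of every polynomial highest weight. Pair this with a Cartan power of a constituent of $\bC[Z']_1$.
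\end{proof}

\begin{theorem}\label{local}
Every quadratic algebra is very good. In particular, every finitely generated subalgebra of a basic algebra is good.
\end{theorem}

\begin{proof}
By noetherian induction and d\'evissage, it suffices to check Proposition \ref{reduction}(ii) for a chart other than $\bC$. Such a chart contains an irreducible $\fu$-invariant $c$ of positive weight. If $c$ has degree $0$, take $\bC[c]$. Otherwise use Lemma \ref{spread}. The last statement follows from Lemma \ref{limits}.
\end{proof}

\section{Elementary Modules}\label{s6}

Fix one of the three families and define $\Phi_d$, a compact group $K_d$, and $\fg$ as follows.
\[
\begin{array}{l|lll}
X&\Phi_d&K_d&\fg\\\hline
\text{Grassmannian}&\bigwedge(V\ot\bC^d\oplus V'\ot(\bC^d)^*)&U(d)&\mathfrak{gl}(V^*\oplus V')\\
\text{spinor variety}&\bigwedge(V\ot\bC^d)&O(d)&\mathfrak{so}(V\oplus V^*)\\
\text{Lagrangian Grassmannian}&\bigwedge(V\ot\bC^{2d})&Sp(d)&\mathfrak{sp}(V\oplus V^*)
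\end{array}
\]
Then $\Phi_d=\Phi_1^{\ot d}$. Skew Howe duality \cite{H} states that $\Phi_d=\bigoplus_\tau L(\tau)\ot\tau$, summed over the irreducible representations of $K_d$. The nonzero $L(\tau)$ are distinct irreducible $\fg$-modules, and each $L(\tau)$ is nonzero once $V$ and $V'$ are large. We regard them as functors, and say that $L(\tau)$ has {\bf level} $d$.

Choose the Borel subalgebra $\fb$ so that highest weight vectors have the least degree in $L(\tau)$, and call this degree $\deg\tau$. The highest weight is $d\varpi-\kappa$, where $\varpi$ is the fundamental weight of $X$ and $\kappa$ is a partition, or pair of partitions, of size $\deg\tau$. If $|\tau|$ is the sum of the absolute values of the highest weight of $\tau$, then $\deg\tau\le|\tau|+d$.

The coordinate ring of $X$ is $A=\bigoplus_d\Phi_d^{K_d}$, and $W=A_1$. We only use those $L(\tau)$ that occur in $W^{\ot d}$. Let $J_r$ be the kernel of the comultiplication $\Sym W\to A^{\ot r}$. It is the ideal of $\sigma_r(X)$. Let $\omega\in W$ span the part of degree $0$, and let $W^{\le n}$ be the part of degree $\le n$.

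Restriction to the big cell embeds $A$ in a basic algebra (set $V'=V$ for Grassmannians). So Theorem \ref{local} applies to the subalgebra of $\Sym W/J_r$ generated by $W^{\le n}$, with level as weight.

\begin{definition}
An {\bf elementary module} is a $\fg^t$-equivariant multigraded module $E$ over $\bigotimes_{s=1}^t\Sym(W_s^{\oplus c})$ such that $E$ is generated in bounded level, has finite length in each level, and is killed by some $J_r$ in each copy of $W$. Here $W_s$ is the copy of $W$ for the $s$th factor of $\fg^t$. We call $s$ a {\bf slot}.
\end{definition}

\begin{lemma}\label{balance}
Let $E$ be elementary.
\begin{enumerate}
\item[(a)] There is $C$ such that each constituent $\boxtimes L(\tau_s)$ of $E$, of levels $d_s$, has $\deg\tau_s\le Cd_s$ for all $s$.
\item[(b)] For each $C'$ there are $n$ and a finitely generated module $E^\flat\subset E$ over the copies of $W^{\le n}$ such that $E^\flat$ contains every vector whose degree in each slot is at most $C'$ times its level there.
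\end{enumerate}
\end{lemma}

\begin{proof}
Write the generators as quotients of tensor powers of $W$. Each multigraded piece of $E$ is then a sum of images of maps from $\boxtimes W^{\ot d_s}$. Any two factors in one slot can be multiplied into the generator first, and the result lies in a fixed module of finite length. So each of these maps kills all but a fixed finite set of $K_2$-types in each such pair of factors.

(a) On $W^{\ot d}$, the Casimir operator of $K_d$ is the sum of the Casimir operators of the $\binom d2$ pairs. So it is $O(d^2)$ on the dual of the image. By the usual formula for its eigenvalues, it is at least a positive constant times $d|\tau|$ on $\tau$.

(b) Write $\Phi_2=\bigwedge(U\ot\bC^2)$, and let $X,Y,h$ be the standard basis of $\mathfrak{sl}_2$ acting on $\bC^2$. Then $h$ is the difference of the degrees in the two factors, and $X-Y$ generates a circle in $K_2$. A functional $F$ supported on the given $K_2$-types satisfies $p(X-Y)F=0$ for a fixed polynomial $p$, of degree $N$ say.

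Suppose $h_0>2N$ and the $h$-components $F_k$ vanish for $|k|<h_0$. The component of the equation in weight $h_0-2N$ reads $Y^NF_{h_0}=0$, so $F_{h_0}=0$. Likewise $F_{-h_0}=0$. Dually, a product of two factors whose degrees differ by more than $2N$ can be rewritten with a smaller difference. By induction on the sum of the squares of the degrees, $E$ is spanned by products in which the degrees in each slot differ by at most $2N$. Take $n\geq C'+2N$.
\end{proof}

\begin{proposition}\label{elementary}
If $E$ is elementary, then $H_i(W_s^{\oplus c};E)$ has bounded level in slot $s$, for each $i$ and $s$.
\end{proposition}

\begin{proof}
We induct on $i$. Write $K=K(W_s^{\oplus c};E)$, and pass to highest weight vectors in the other slots. Level and degree will refer to slot $s$. We show that $L(\tau)$ does not occur in $H_i(K)$ when its level $d$ is large. Let $C'$ be a constant, large in terms of $i$ and the constant $C$ of Lemma \ref{balance}.

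\emph{Case 1: $\deg\tau\le C'd$.} Choose $E^\flat$ and $n$ for the constant $2C'$. In degrees $\le C'd$, levels near $d$, and homological degrees $\le i+1$, the Koszul complexes of $(W_s^{\le n})^{\oplus c}$ on $E$ and on $E^\flat$ agree. By Theorem \ref{local} they are exact in homological degrees $\le i$ for large $d$. Filtering $K$ by the number of exterior factors of degree $>n$ shows that $K$ is exact there too.

\emph{Case 2: $\deg\tau>C'd$.} Evaluate on a large space, and identify $\tau$ with the highest weight $d\varpi-\kappa$. We may assume $L(\tau)$ occurs in $K_i$. Each factor $W$ changes each coordinate of a weight by at most $2$. So there is $s_0$, depending only on $C$, such that $\kappa_{s_0}\le d/8$. Hence there is a simple root $\alpha$, within distance $s_0+1$ of the node of $\varpi$, with $\langle\tau,\alpha^\vee\rangle\ge d/(8s_0)$. Indeed, if all parts of $\kappa$ are at most $d/4$ we take that node, and otherwise we take a large gap in $\kappa$.

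For a weight $\chi$ of level $k$, let $z(\chi)\geq0$ be the coefficient of $\alpha$ in $k\varpi-\chi$. A weight vector of $W$ of degree $2j$ has $j-2s_0\le z\le 2j$. So the highest weights $\mu$ of $E$ in levels $\le d$ have $z(\mu)\le Cd$, while $z(\tau)>2^{i+1}Cd$ by the choice of $C'$.

Let $\fp=\mathfrak l\oplus\mathfrak n$ be the maximal parabolic of $\alpha$. For any finite-dimensional $\fb$-module $Y$ we have \cite{PRV}
\begin{equation}\label{prv}
\Hom_\fb(\bC_\tau,Y\ot L(\mu))=\{y\in Y_{\tau-\mu}: e_\beta^{\langle\mu,\beta^\vee\rangle+1}y=0\text{ for all simple }\beta\}.
\end{equation}
Let $Y$ be a $\fp$-subquotient of $\bigwedge^kW^{\oplus c}$ with $k\le i+1$. For large $d$ the condition for $\beta=\alpha$ is automatic. So \eqref{prv} is a multiplicity space for $\mathfrak l$, and it is exact in $Y$.

To an exterior monomial attach the sequence $z_1\ge z_2\ge\cdots$ of values of $z$ on its factors, and put $n_a=z(\tau)-z_1-\dots-z_a$. If $n_a<z_a$ for some $a$, its \emph{label} is $(z_1,\dots,z_a)$ for the least such $a$. Otherwise its label is the whole sequence. Order labels lexicographically, with a proper prefix counted as smaller. Deleting a factor or applying $\mathfrak n$ does not increase the label. So the labels filter $K$ by $\fp$-subcomplexes, and it suffices to treat each graded piece.

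For a label of the second kind, $n_a\ge n_{a-1}/2$ for all $a$. Thus the last $n_a$ exceeds $Cd$, and \eqref{prv} is zero. For a label $(z_1,\dots,z_a)$ of the first kind, the remaining factors together with $E$ have total $z$-value at most $n_a<z_a$ in the relevant weights. So the label puts no restriction on them. In these weights the graded piece is $S\ot K[a]$, where $S$ is spanned by the monomials with sequence $(z_1,\dots,z_a)$ and $\mathfrak n$ acts trivially on $S$. Finally,
\[
\Hom_\fb(\bC_\tau,S\ot K[a])=\Hom_{\fb\cap\mathfrak l}(\bC_\tau,S\ot K^{\mathfrak n}[a]).
\]
This is exact in degree $i$, because $K$ is a complex of semisimple $\fg$-modules and $H_{i-a}(K)$ vanishes in level $d-a$ by induction.
\end{proof}

\begin{lemma}\label{vacuum}
If an elementary module has bounded level in each fixed degree, then it has bounded level.
\end{lemma}

\begin{proof}
The orthogonal complement of $J_r$ in $\Sym^nW$ is spanned by products $x_1^{n_1}\cdots x_r^{n_r}$ of vectors in the highest weight orbit. So $\Sym^nW=(J_r)_n+A_k\Sym^{n-k}W$ for $n\ge rk$, where $A_k\subset\Sym^kW$ is the Cartan component.

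Suppose $E$ is unbounded and generated by $E_{\le e}$. Then for some copy of $W$ we have $A_kE_{\le e}\neq0$ for all $k$. Since $\omega^k$ generates $A_k$, we get $\omega^kE_{\le e}\ne0$. The degree-lowering part of $\fg^t$ kills $\omega$, so it kills some nonzero multihomogeneous vector $\omega^kv$. By Lemma \ref{balance}(a), the degree of this vector in each slot is at most $C$ times its level.

Choose $E^\flat$ for the constant $2C$. By hypothesis $\omega$ is locally nilpotent, so $\omega^{k_0}E^\flat=0$ for some $k_0$. If $k\ge2k_0$, then $\omega^{k-k_0}v\in E^\flat$. Hence $\omega^kv=0$, a contradiction.
\end{proof}

\section{The Category of Clusters}\label{s7}

A {\bf system} $M$ assigns to each finite set $S$ a $\fg^S$-module $M(S)$, which is a sum of modules $\boxtimes_{s\in S}L(\tau_s)$ with finite multiplicities. It assigns to each map $S'\to S$, functorially, a map $M(S)\to M(S')$ that is equivariant along $\fg^S\to\fg^{S'}$ and compatible with levels. Kernels, cokernels and tensor products are formed for each $S$ separately.

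For example, if $L$ is irreducible of positive level, then $\ul L(S)=\bigoplus_{s\in S}L_s$ is a system. One should think of $M(S)$ as the result of replacing $X$ by a disjoint union of copies of $X$ indexed by $S$.

For a $\fg^t$-module $E$, put $I(E)(S)=\bigoplus_{f\colon[t]\to S}f^*E$. Then
\[
\Hom(M,I(E))=\Hom_{\fg^t}(M([t]),E),
\]
so $I(E)$ is injective. A {\bf standard} system is a finite sum of systems $I(E)$ in which $E$ has finite length and positive level in every slot. Equivalently, it is a finite sum of products $\ul L_1\ot\dots\ot\ul L_t$.

\begin{proposition}\label{coherent}
For every map $\varphi\colon I'\to I$ of standard systems, there is a standard system $I''$ and a map $\psi\colon I\to I''$ with $\ker\psi=\operatorname{im}\varphi$.
\end{proposition}

\begin{proof}
We may fix the total level $d$. A set partition $\pi$ of $[d]$ gives a product subgroup $K_\pi\subset K_d$ and a Young subgroup $\Sigma_\pi\subset\Sigma_d$. For an irreducible representation $\tau$ of $K_\sigma$, let $H_{\sigma,\tau}$ be the sum of its translates $w\tau$, over $w\in\Sigma_d/\Sigma_\sigma$. The group $\Sigma_d$ acts on it. A continuous function on $K_\pi$ acts by integration on the summands where $\pi$ refines $w\sigma$, and by zero on the others. Let $\cA$ be the $C^*$-algebra generated by these operators on the sum of all $H_{\sigma,\tau}$.

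By Howe duality, $E$ corresponds to a finite-dimensional representation $\rho$ of some $K_\pi$. If $\sigma$ has $t$ blocks, the multiplicity space of $\boxtimes L(\tau_s)$ in $I(E)([t])$ is the image of averaging over $K_\pi$ on $H_{\sigma,\tau}\ot\rho$. By Frobenius reciprocity, a map of standard systems is a sum of composites of a permutation, a $K_\pi$-map $\rho\to\rho'$, and averaging over a coarser $K_{\pi'}$. Thus standard systems are given by projections, and maps by matrices, with entries in $\cA$ independent of $(\sigma,\tau)$.

\emph{Products.} Let $a$ and $b$ be continuous functions on $K_\pi$ and $K_{\pi'}$. We claim that $ab$ lies in the image of $C^*(K_{\pi\vee\pi'})$. The two Lie algebras generate that of $K_{\pi\vee\pi'}$. So for large $n$ the product map $(K_\pi\times K_{\pi'})^n\to K_{\pi\vee\pi'}$ is a submersion almost everywhere. This includes the other components in the orthogonal case, since each component contains a diagonal sign matrix, which normalizes both groups. Hence $(abb^*a^*)^n$ is an $L^1$ function. By the Riemann--Lebesgue lemma, the norm of $ab$ tends to $0$ on the irreducible representations of $K_{\pi\vee\pi'}$, which is the claim.

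Let $\cA_k$ be the closed span of the $\Sigma_d$-translates of functions on those $K_\pi$ with at most $k$ blocks. By the claim it is an ideal. Its elements have norm tending to $0$ on the spaces $H_{\sigma,\tau}$ with $k$ blocks.

\emph{Irreducible representations.} Take an irreducible representation of $\cA/\cA_k$ that does not kill $\cA_d$. Choose $\sigma$ with as few blocks as possible such that $C^*(K_\sigma)$ acts nontrivially. It has more than $k$ blocks. Choose an irreducible $K_\sigma$-subrepresentation $\tau$. By the claim, functions on $K_\pi$ kill $w\tau$ unless $\pi$ refines $w\sigma$, and in that case they act through $K_{w\sigma}$. So the representation is a quotient of $H_{\sigma,\tau}$.

\emph{Construction of $\psi$.} Let $p$ be the projection defining $I$. If $\psi\varphi=0$, then exactness at $(\sigma,\tau)$ is equivalent to invertibility of
\[
\Theta=\varphi\varphi^*+\psi^*\psi+1-p
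\]
on $H_{\sigma,\tau}$. Start with $\psi=0$ and $k=d$. Suppose exactness holds whenever $\sigma$ has more than $k$ blocks. Then $\Theta$ is invertible in every irreducible representation of $\cA/\cA_k$, so it is invertible modulo $\cA_k$. Thus exactness fails for only finitely many $(\sigma,\tau)$ with $k$ blocks. Let $E$ be the sum of the corresponding isotypic parts of $(\operatorname{coker}\varphi)([k])$, and add the map $I\to I(E)$ to $\psi$. Now exactness holds for $k$ blocks as well. Descend to $k=0$.
\end{proof}

A system is {\bf tame} if in each level it is the kernel of a map of standard systems. Standard systems are injective, so Proposition \ref{coherent} implies formally that tame systems are closed under kernels, images and cokernels. They are also closed under tensor products and summands.

Write $M(S)^+$ for the part with positive level in every slot. For tame $M$ we have $M(S)=\bigoplus_{S'\subset S}M(S')^+$, since this holds for standard systems. The {\bf number of slots} of $M$ is the largest $t$ with $M([t])^+\neq0$.

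\begin{lemma}\label{top}
If $M$ is tame with $t$ slots, then $M([t])^+$ has finite length in each level.
\end{lemma}

\begin{proof}
Embed one level of $M$ in a standard system. Consider a summand $I(E)$ with $k>t$ slots. Every surjection $[k]\to[t]$ factors through a surjection onto $[t+1]$. So the maps $I(E)([t])^+\to I(E)([t+1])^+$ are jointly injective. Therefore $M([t])^+$ lies in the summands with exactly $t$ slots, where it has finite length.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{s8}

Let $P=\ul W^{\oplus c}$. A tame $\Sym P$-module $M$ is {\bf admissible} if it is generated in bounded level, has finitely many slots, and there is $r$ such that every $M(S)$ is killed by $J_r$ in each copy of $W$. We say $M$ has {\bf bounded syzygies} if each $H_i(P;M)$ has bounded level. As for smallness, this property passes from any two terms of a short exact sequence to the third, and it implies generation in bounded level.

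The {\bf width} of a system is the least $w$ with the following property: for some $e$, every constituent has at most $w$ slots of level greater than $e$.

\begin{theorem}\label{main}
Admissible modules have bounded syzygies.
\end{theorem}

\begin{proof}
Let $M$ have width $w$ and $t$ slots. We induct on $(w,t)$ lexicographically, for all $c$ and $r$ at once. If $w=0$, then $M$ has bounded level and there is nothing to prove. Assume $w>0$.

\emph{Step 1: separating the clusters.} The module $M([t])$ is the sum of its parts $M(S')^+$ over $S'\subset[t]$. In each part, take the elements killed by $\prod_{s\notin S'}W_s^{\oplus c}$. Together they form a submodule. Let $E=\bigoplus E_{S'}$ be the quotient. Then $E_{[t]}=M([t])^+$, and $E_{S'}$ embeds in the space of equivariant maps from $\boxtimes_{s\notin S'}W_s^{\oplus c}$ to $E_{[t]}$. So $E$ is elementary, by Lemma \ref{top}. Put
\[
B=\bigoplus_{S'\subset[t]}I(E_{S'}),\qquad\text{so that}\qquad B(S)=\bigoplus_{S'\subset[t]}\ \bigoplus_{f\colon S'\to S}f^*E_{S'}.
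\]
This is a module over $t$ copies $P_1,\dots,P_t$ of $P$. The part of $P_k$ in slot $s\in S$ acts through slot $k$ of $E$. It preserves the summand $f$ if $f(k)=s$, kills it if $f(k)\neq s$, and extends $f$ by $k\mapsto s$ if $k\notin S'$. The module $B$ is admissible, with $t$ slots and width at most $w$. The structure maps of $M$ give a map $M\to B^{\Sigma_t}$. It is linear for the diagonal $P\subset\bigoplus P_k$, and it is bijective on $M([t])^+$.

Filter $E$ by truncating the level in each slot. We obtain finitely many elementary pieces in which each slot either has one fixed level, or has only levels above the bound in the definition of width. Call the latter slots \emph{long}. Each piece has at most $w$ of them. Proposition \ref{elementary}, applied to the pieces, has two consequences.
\begin{enumerate}
\item[(a)] $B$ has bounded syzygies over $P_1\oplus\dots\oplus P_t$.
\item[(b)] Each $H_i(P;B)$ has width at most $w/2$. Indeed, on the summand $f$, its level in slot $s$ is bounded unless $f^{-1}(s)$ contains two long slots.
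\end{enumerate}

\emph{Step 2: reduction to a submodule of $B$.} Choose $e$ such that $M$, $E$ and $E_{[t]}$ are generated in levels $\le e$. Let $\bar M=\Sym(P)\cdot B_{\le e}$. It suffices to show that $\bar M$ has bounded syzygies over $P$. For then its summand $\bar M^{\Sigma_t}$ does too. The cokernel of $M\to\bar M^{\Sigma_t}$ is admissible with fewer slots, so the image has bounded syzygies. The kernel is then admissible with fewer slots, and we conclude by induction.

\emph{Step 3: filtering $B$.} Let
\[
G=\bigoplus_{j\ge0}\ \bigoplus_{k>e}P^jB_k/P^{j+1}B_{k-1}.
\]
This is a tame module over $P\oplus P_1\oplus\dots\oplus P_t$, where $P$ raises $j$. It is generated by a quotient of $B_{e+1}$, and it is killed by $J_{rt}$ in each copy of $W$. Since $E_{[t]}$ is generated in levels $\le e$, we have $G([t])^+=0$. By induction $G$ has bounded syzygies. In particular each $H_i(P;G)$ is supported in finitely many $j$.

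Let $K^j\subset K(P;B)$ be the subcomplex with terms $\bigwedge^kP\ot P^{j-k}B$. In level $d$, the complex $K^{d-e}$ is $K(P;\bar M)$, and $K^j/K^{j+1}$ for $j<d-e$ is a piece of $K(P;G)$. So for each $i$ there is $j$ with
\begin{equation}\label{final}
H_i(P;\bar M)_d\cong H_i(K^j)_d\qquad\text{for all } d\ge j+e.
\end{equation}

\emph{Step 4: $T=H_i(K^j)$ is admissible over $\bigoplus P_k$.} The module $B/P^kB$ is filtered by quotients of $P^{\ot n}\ot H_0(P;B)$ with $n<k$. By (b) it has width less than $w$, so it has bounded syzygies by induction. By (a), the terms of $K^j$ have bounded syzygies as well. Comparing $K^j$ with $K(P;B)$ and using (b) again, all homology of $K^j$ has width less than $w$.

The lowest homology of a complex of modules with bounded syzygies is generated in bounded level. Here it is therefore admissible, and it has bounded syzygies by induction. Passing to the next module of cycles and repeating, we find that every $H_k(K^j)$ is admissible.

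\emph{Step 5: $T$ has bounded level.} Fix $S$. In any fixed degree, the terms of $K(P;\bar M)(S)$ are finitely generated over the polynomial ring on the finitely many copies of $\omega$. These variables kill the homology. So by \eqref{final}, $T(S)$ has bounded level in each fixed degree.

Suppose $T$ is unbounded, and take the largest $t'$ such that $T([t'])^+$ is unbounded. A high truncation of $T$ has $t'$ slots. By Lemma \ref{top}, its part $T([t'])^+$ is elementary. Lemma \ref{vacuum} says that it is bounded, which is a contradiction. So $T$ has bounded level, and by \eqref{final} so does $H_i(P;\bar M)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
A quadric is a hypersurface whose higher secant varieties fill the ambient space, and there are only two exceptional spaces. So it suffices to treat each of the three families in \S\ref{s6}.

Let $\ul A=\bC\oplus\bigoplus_{d>0}\ul{A_d}$, and let $M$ be the image of the comultiplication $\Sym\ul W\to\ul A^{\ot r}$. It is tame and generated in level $0$. It has at most $r$ slots, and $J_r$ kills it in every slot. By Theorem \ref{main}, $H_i(\ul W;M)$ vanishes above some level $C(i,r)$.

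On a one-element set, $M$ is $\Sym W/J_r$. Evaluation on finite-dimensional spaces is exact, and it turns this functor into $\bC[\sigma_r(X)]$, with level as the usual grading. This proves Theorem \ref{B}, and Theorem \ref{A} is the case $i=1$.
\end{proof}

\end{document}
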